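\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hs}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\title[The Kakeya maximal theorem in higher rank]
{Rootwise capacity estimates and the Kakeya maximal theorem in higher rank}
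\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fp$ be the tangent space of an irreducible symmetric space of dimension $n$ and rank $r$. We prove that the Kakeya maximal operator formed with the Cartan subspaces of $\fp$ is bounded on $L^{n/r}$, up to an arbitrarily small power of the scale. The exponent $n/r$ is optimal. In rank one the statement is the Kakeya maximal conjecture, recently proved by OpenAI, and that case yields only the exponent $n-r+1$ in general. Our proof is self-contained and uses a quaternionic Monge--Amp\`ere capacity. We show that, with respect to this capacity, affine subspaces of any dimension can all be moved to the origin at logarithmic cost. We then prove a rootwise form of Weyl's integration formula for the capacity, by induction over Levi subsystems. As an application, we obtain the square function form of the Fourier restriction conjecture for regular isotropy orbits at the critical exponent $2n/(n-r)$.
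\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Cartan subspaces}

Let $G$ be a connected noncompact simple Lie group with finite center, real or complex. Let $K$ be a maximal compact subgroup, with Haar probability measure $\mathrm dk$, and let $\mathfrak g=\mathfrak k\oplus\fp$ be the Cartan decomposition. We write $kX$ for $\operatorname{Ad}(k)X$. Fix a maximal abelian subspace $\fa\subset\fp$, with restricted root system $\Phi$, positive system $\Phi^+$, and multiplicities $m_\alpha$. Put
\[
 n=\dim\fp,\qquad r=\dim\fa,\qquad N=n-r=\sum_{\alpha\in\Phi^+}m_\alpha .
\]

The \emph{Cartan subspaces} $k\fa$ cover $\fp$, and Weyl's integration formula describes their overlap through the density $\prod_{\alpha\in\Phi^+}|\alpha|^{m_\alpha}$. The Kakeya problem asks whether they can overlap substantially more once each of them is translated. For $0<\delta\le1/2$, define the plates
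\[
 T_k^\delta=\{k(X+Y):X\in\fa,\ Y\in\fa^\perp,\ |X|\le1,\ |Y|\le\delta\}
\]
and the maximal function
\[
 \cK_\delta f(k)=\sup_{x\in\fp}\frac1{|T_k^\delta|}\int_{x+T_k^\delta}|f| .
\]
Our main result says that translation gains essentially nothing.

\begin{theorem}[Kakeya maximal estimate for Cartan subspaces]\label{thm:main}
For every $\eps>0$ there is a constant $C_{G,\eps}$ such that, for all $0<\delta\le1/2$ and $f\in L^{n/r}(\fp)$,
\begin{equation}\label{eq:main}
 \|\cK_\delta f\|_{L^{n/r}(K)}\le C_{G,\eps}\,\delta^{-\eps}\|f\|_{L^{n/r}(\fp)} .
\end{equation}
\end{theorem}

If $f$ is the indicator function of a ball of radius $\delta$, then $\cK_\delta f\gtrsim\delta^r$ and $\|f\|_p\asymp\delta^{n/p}$. Hence $n/r$ cannot be lowered. Interpolation with the trivial bounds on $L^1$ and $L^\infty$ shows that the norm of $\cK_\delta:L^p\to L^p$ is $\delta^{-\max\{n/p-r,\,0\}+o(1)}$ for every $1\le p\le\infty$.

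For $r=1$ the plates are tubes, and \eqref{eq:main} is the Kakeya maximal conjecture in $\R^n$. C\'ordoba \cite{Cor} proved it in the plane, and Wang and Zahl \cite{WZ} proved its consequence for Hausdorff dimension in $\R^3$. It follows in all dimensions from OpenAI's recent manuscript on local smoothing \cite{OAI}; see also \cite{XW}. Our argument includes this case, but the new content of Theorem~\ref{thm:main} is the case $r\ge2$. Slicing the plates into tubes and applying the theorem for lines gives \eqref{eq:main} only with $n-r+1$ in place of $n/r$.

For example, let $G=\mathrm{SL}(d,\mathbb C)$. Then $\fp$ consists of the traceless Hermitian matrices, and a Cartan subspace consists of those that are diagonal in a given orthonormal basis. A set occupying a fraction $\lambda$ of some translate of every $T_k^\delta$ has measure $\gtrsim\delta^\eps\lambda^{d+1}$ by Theorem~\ref{thm:main}. Slicing gives $\delta^\eps\lambda^{d^2-d+1}$.

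\subsection{Two estimates for a capacity}

For a Euclidean space $V$, put $\wt V=V\otimes\im\HH\cong V^3$, where $\HH$ denotes the quaternions. We identify $V$ with $V\otimes\mathbf i$, and let real linear maps act on the first factor. In Section~\ref{sec:cap} we define a capacity $\Cp_V$ on the open subsets of $\wt V$. It transforms under $\mathrm{GL}(V)$ as Lebesgue measure on $V$ does. The following result involves no Lie theory and treats all subspaces at once. Here $B_R$ is the open ball of radius $R$ about the origin, and $|\cdot|_d$ is $d$-dimensional measure.

\begin{theorem}[Centering]\label{thm:center}
Let $R\ge2$, and let $E\subset V\cap B_R$ be finite and nonempty. There is an open set $E^\star\subset B_{16R}\subset\wt V$ such that
\[
 \Cp_V(E^\star+B_1)\le C\,\#E
\]
and, for every subspace $F\subset V$ of dimension $d\ge1$ and every $c\in V$,
\[
 \bigl|(E+B_1)\cap(c+F)\bigr|_d\le C(\log R)^d\,\Cp_F(E^\star\cap\wt F).
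\]
The constant $C$ depends only on $\dim V$.
\end{theorem}

The corresponding statement for Lebesgue measure is false; see Remark~\ref{rem:lebesgue}. We must therefore estimate the overlap of the central subspaces $k\wt\fa$ in terms of capacity, and here the roots enter. For $q\in\wt\fa$, each $\alpha(q)$ is an imaginary quaternion. Put
\[
 \Omega(q)=\prod_{\alpha\in\Phi^+}(1+|\alpha(q)|)^{m_\alpha}.
\]

\begin{theorem}[Rootwise integration inequality]\label{thm:weyl}
For all $\eps>0$, $R\ge2$, $J>0$, and all open sets $A\subset B_R\subset\wt\fp$,
\[
 J\int_K\Cp_\fa\{q\in\wt\fa:kq\in A,\ \Omega(q)>J\}\dd k
 \le C_{G,\eps}R^\eps\,\Cp_\fp(A+B_1).
\]
\end{theorem}

\subsection{Fourier transforms on orbits}

Let $\Lambda\in\fa$ be regular, and let $\sigma$ be the invariant probability measure on the orbit $K\Lambda$. The functions
\[
 \cE f(x)=\int_{K\Lambda}f(\xi)e^{i\langle\xi,x\rangle}\dd\sigma(\xi)
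\]
are joint eigenfunctions of the $K$-invariant differential operators with constant coefficients on $\fp$, and $\cE1$ is the Euclidean spherical function. For complex $G$, its restriction to $\fa$ is a multiple of a Weyl alternant divided by the product of the positive roots. It satisfies the rootwise bound $|\cE1|\lesssim\Omega^{-1/2}$ on $\fa$, and hence lies in $L^p(\fp)$ for
\[
 p>p_c:=\frac{2n}{n-r}.
\]
For fixed regular $\Lambda$ this goes back to Clerc \cite{Cle}; see also Marshall \cite{Mar}. Bounds that are uniform in $\Lambda$ were obtained by Brumley, Marshall, Matz, and Peterson \cite{BMMP}, and, together with all radial derivatives in the complex case, by Li and Zhang \cite{LZ}.

A principal use of such bounds is to estimate eigenfunctions that have no symmetry. Mockenhaupt \cite{Moc} proved that $\cE:L^2\to L^p$ for $p>2(n+r)/(n-r)$, and Harris, Hou, and Huang \cite{HHH} recently obtained the endpoint. The analogue of Stein's restriction conjecture predicts that, for $L^p$ data, the threshold is the one set by the spherical function:
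\begin{equation}\label{eq:restriction}
 \|\cE f\|_{L^{p_c}(B_R)}\lesssim_\eps R^\eps\|f\|_{L^{p_c}(\sigma)} .
\end{equation}
The normal spaces of $K\Lambda$ are the Cartan subspaces. Thus, as for the sphere \cite{Bou}, Theorem~\ref{thm:main} is the geometric part of \eqref{eq:restriction}. It gives the following estimate.

\begin{theorem}[Critical square function estimate]\label{thm:square}
Let $R\ge4$, and partition $K\Lambda$ into finitely many measurable sets $\theta$ of diameter at most $R^{-1/2}$. For every $\eps>0$,
\[
 \Bigl\|\Bigl(\sum_\theta|\cE(f1_\theta)|^2\Bigr)^{1/2}\Bigr\|_{L^{p_c}(B_R)}
 \le C_{G,\Lambda,\eps}R^\eps\|f\|_{L^{p_c}(\sigma)} .
\]
\end{theorem}

By Khinchin's inequality, \eqref{eq:restriction} holds on average when the pieces $f1_\theta$ of an arbitrary $f$ receive random signs. We do not prove \eqref{eq:restriction} itself.

\subsection{Proof strategy and organization}

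The idea of adjoining two auxiliary variables and using the quaternionic Monge--Amp\`ere operator is due to OpenAI \cite{OAI}. We know that argument through the summary of Lee and Rose \cite[\S1.3.3]{LR}, and we use none of its results. It solves an equation for each value of time and compares the resulting energies by the maximum principle.

We instead solve one obstacle problem on $\wt V$. Its solution $u<0$ is bounded away from zero near $E$ and has Monge--Amp\`ere mass $O(\#E)$. The main point is that $1/u$ is Lipschitz with an absolute constant. The sublevel set of $u$ at height $-1/R$ is therefore insensitive to translations of size $R$, and $E^\star$ is a dilate of such a set. Our model for this step is the work of Ellenberg and Erman \cite{EE} over finite fields, where a set is degenerated to a scheme supported at the origin.

Theorem~\ref{thm:weyl} is proved by descent on the rank, as are the alternant estimates in \cite{LZ}. Near a point $q_0$, the roots that vanish at $q_0$ form a Levi subsystem, to which the induction hypothesis applies. The remaining roots are handled by a local slicing inequality.

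Section~\ref{sec:cap} introduces the capacity, and Section~\ref{sec:obstacle} proves Theorem~\ref{thm:center}. Section~\ref{sec:slice} proves the slicing inequality, and Section~\ref{sec:induction} carries out the induction. Section~\ref{sec:final} deduces Theorems~\ref{thm:main} and~\ref{thm:square}.

\subsection*{Notation}
Constants implied by $\lesssim$ and $\asymp$ may depend on $G$, $\Lambda$, $\eps$, and the dimensions involved. They never depend on $R$, $J$, $\delta$, or the sets and functions being estimated. Balls lie in the ambient space under discussion, except that $B^F_\rho$ and $B^F(q,\rho)$ denote balls in $\wt F$.

\section{The quaternionic Hessian and its capacity}\label{sec:cap}

Quaternionic plurisubharmonic functions were developed by Alesker \cite{Ale}. We need those that are independent of the real parts of their variables. The capacity below follows Bedford and Taylor \cite{BT82}; see \cite{WanZ} for domains in $\HH^n$. We prove the properties that we use. In Sections~\ref{sec:cap}--\ref{sec:slice}, $V$ is any Euclidean space and $n=\dim V$.

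\subsection{The Moore determinant}

A quaternionic $n\times n$ matrix is Hermitian if $A^*=A$. We write $A\ge0$ if also $w^*Aw\ge0$ for all $w\in\HH^n$. We use the following standard facts \cite[\S1]{Ale}, \cite{Asl}.
\begin{enumerate}
\item The Moore determinant is a real homogeneous polynomial of degree $n$ on the Hermitian matrices. It agrees with the usual determinant on real symmetric matrices and is multiplicative on block diagonal matrices.
\item For every quaternionic $n\times n$ matrix $C$, one has $\det(CAC^*)=\det(CC^*)\det A$.
\item The symmetric multilinear form $\sD$ with $\sD(A,\dots,A)=\det A$ is nonnegative when all its arguments are $\ge0$.
\end{enumerate}
In particular, $\det$ is monotone on nonnegative matrices. Let $F\subset\R^n$ have dimension $d$, let $A_F$ be the compression of $A$ to $F\otimes\HH$, and let $\Pi$ be the orthogonal projection onto $F^\perp$. Then
\begin{equation}\label{eq:block}
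 \det(A+t\Pi)\ge t^{n-d}\det A_F\qquad(A\ge0,\ t>0).
\end{equation}
Indeed, the left side is a polynomial in $t$ with nonnegative coefficients. Applying (2) with $C=I-\Pi+t^{-1/2}\Pi$ shows that $t^{d-n}\det(A+t\Pi)\to\det A_F$ as $t\to\infty$.

\subsection{Plurisubharmonic functions}

An orthonormal basis identifies $\wt V$ with $(\im\HH)^n$, with inner product $\langle\xi,q\rangle=\re(\xi^*q)$. Write $q_j=\sum_aq_{ja}a$, where $a$ runs over $\mathbf i,\mathbf j,\mathbf k$. For a real function $u$, define the Hermitian matrix
\[
 \Hs u=\Bigl(\sum_{a,b}a\bar b\,\frac{\partial^2u}{\partial q_{ja}\partial q_{lb}}\Bigr)_{1\le j,l\le n}.
\]
Thus $\Hs u$ is the image of $D^2u$ under the linear map $\xi\otimes\xi\mapsto\xi\xi^*$. For $w\in\HH^n$,
\begin{equation}\label{eq:line}
 w^*\Hs u(q)\,w=\sum_{e\in\{1,\mathbf i,\mathbf j,\mathbf k\}}D^2u(q)[\im(we),\im(we)],
\end{equation}
since both sides equal $|\xi^*w|^2$ when $D^2u=\xi\otimes\xi$. The right side is the Laplacian at $s=0$ of
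\[
 s\longmapsto u(q+\im(ws)),\qquad s\in\HH\cong\R^4 .
\]
We call a continuous function $u$ \emph{psh} if all these functions of $s$ are subharmonic. For smooth $u$, this means $\Hs u\ge0$. The property is local. It is preserved by sums, continuous suprema, mollification, and composition with convex nondecreasing functions. It is also preserved by restriction to $q+\wt F$, for a subspace $F\subset V$, and the Hessian of the restriction is $(\Hs u)_F$.

Our basic example is
\begin{equation}\label{eq:kappa}
 \kappa(q)=-(1+|q|^2)^{-1/2},\qquad
 \Hs\kappa=\frac3{(1+|q|^2)^{3/2}}\Bigl(I-\frac{qq^*}{1+|q|^2}\Bigr)>0 .
\end{equation}
Its determinant $\det\Hs\kappa=3^n(1+|q|^2)^{-3n/2-1}$ is integrable on $\wt V\cong\R^{3n}$.

\begin{lemma}[Integration by parts]\label{lem:parts}
If $u_0,\dots,u_n$ are smooth and $u_0$ has compact support, then
\[
 \int u_0\,\sD(\Hs u_1,\Hs u_2,\dots,\Hs u_n)=\int u_1\,\sD(\Hs u_0,\Hs u_2,\dots,\Hs u_n).
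\]
In particular, $\int(\det\Hs u-\det\Hs v)=0$ if $u$ and $v$ are smooth and agree outside a compact set.
\end{lemma}

\begin{proof}
After cutting off away from $\supp u_0$, all the functions have compact support. By Fourier inversion, it suffices to show that $\sD(\xi_1\xi_1^*,\dots,\xi_n\xi_n^*)$ is unchanged when $\xi_1$ is replaced by $\xi_0=-\xi_1-\dots-\xi_n$. Let $C$ have columns $\xi_1,\dots,\xi_n$. By (2),
\[
 \det\Bigl(\sum_jt_j\xi_j\xi_j^*\Bigr)=t_1\cdots t_n\det(CC^*),
\]
so the quantity in question is $\det(CC^*)/n!$. The replacement multiplies $C$ on the right by a real matrix of determinant $-1$. By (2), this preserves $\det(CC^*)$. For the last assertion, expand the difference by multilinearity and take $u_0=u-v$ and $u_1=1$.
\end{proof}

\subsection{The capacity}

For an open set $A\subset\wt V$, define
\[
 \Cp_V(A)=\sup\Bigl\{\int_A\det\Hs\phi:\ \phi\in C^\infty(\wt V)\text{ is psh},\ 0\le\phi\le1\Bigr\}.
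\]
This set function is monotone, subadditive, translation invariant, and continuous along increasing unions. For $g\in\mathrm{GL}(V)$ we have $\det\Hs(\phi\circ g)=(\det g)^2(\det\Hs\phi)\circ g$, while $g$ has Jacobian $|\det g|^3$ on $\wt V$. Hence
\begin{equation}\label{eq:scaling}
 \Cp_V(gA)=|\det g|\Cp_V(A).
\end{equation}
By Fatou's lemma, all capacities that we integrate over a parameter are lower semicontinuous in that parameter.

Part (a) of the next lemma is B\l ocki's inequality \cite{Blo} in our setting.

\begin{lemma}[Capacity of sublevel sets]\label{lem:sublevel}
Let $u$ be smooth and psh on $\wt V$, and suppose that $\{u<t\}$ is bounded.
\begin{enumerate}
\item[(a)] For $s<t$, one has $(t-s)^n\Cp_V\{u<s\}\le n!\int_{\{u<t\}}\det\Hs u$.
\item[(b)] If $u\le0$ and $t<0$, then $\int_{\{u<t\}}\det\Hs u\le|t|^n\Cp_V\{u<t\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\phi$ be as in the definition of capacity. If $h$ is smooth, convex, nonincreasing, and zero on $[t,\infty)$, then $h(u)$ has compact support and $\Hs(h(u))\ge h'(u)\Hs u$. Lemma~\ref{lem:parts} and $-1\le\phi-1\le0$ give
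\[
 \int h(u)\sD(\Hs\phi,\dots)=\int(\phi-1)\sD(\Hs(h(u)),\dots)\le\int-h'(u)\sD(\Hs u,\dots),
\]
where each omitted argument is $\Hs u$ or $\Hs\phi$. Now let $h(x)$ be a smooth average of $(t'-x)_+^n$ over $t'\in(t-\eta,t)$. Applying the inequality successively to $h,-h',\dots,(-1)^{n-1}h^{(n-1)}$ yields
\[
 \int h(u)\det\Hs\phi\le n!\int_{\{u<t\}}\det\Hs u .
\]
Since $h(u)\ge(t-\eta-s)^n$ on $\{u<s\}$ for small $\eta$, letting $\eta\to0$ proves (a).

(b) For $s<t$, choose a smooth convex nondecreasing $\chi\ge s$ with $\chi(x)=x$ for $x\ge(s+t)/2$. Then $\chi(u)$ is psh, takes values in $[s,0]$, and equals $u$ outside a compact subset of $\{u<t\}$. By Lemma~\ref{lem:parts},
\[
 \int_{\{u<t\}}\det\Hs u=\int_{\{u<t\}}\det\Hs(\chi(u))\le|s|^n\Cp_V\{u<t\}.
\]
Let $s\to t$.
\end{proof}

Taking $u=|q|^2$ in (a) shows that bounded open sets have finite capacity.

\begin{lemma}[Two lower bounds]\label{lem:lower}
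\leavevmode
\begin{enumerate}
\item[(a)] If $R\ge2$ and $S\subset V\cap B_R$ is measurable, then $|S|_n\lesssim(\log R)^n\Cp_V(S+B_1)$.
\item[(b)] If $A\subset\wt V$ is open, $F\subset V$ is a nonzero subspace, and $\tau>0$, then $\Cp_F(A\cap\wt F)\lesssim_\tau\Cp_V(A+B_\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use $\kappa$ in one variable to define
\[
 \phi(q)=\sum_{j=1}^n\int_{-R}^R\kappa(q_j-t\mathbf i)\dd t .
\]
This function is psh, $|\phi|\lesssim\log R$, and $\Hs\phi\gtrsim I$ on $S+B_1$ by \eqref{eq:kappa}. The volume of $S+B_1$ in $\wt V$ is $\gtrsim|S|_n$, which proves (a).

For (b), let $\phi$ be admissible for $\Cp_F$. The function $\phi(q')+\kappa(q'')$ on $\wt F\times\wt{F^\perp}$ is psh, has oscillation at most $2$, and has block diagonal Hessian. Integrate its determinant over $(A\cap\wt F)\times B_\tau^{F^\perp}\subset A+B_\tau$.
\end{proof}

\section{The obstacle problem and the centering theorem}\label{sec:obstacle}

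We first construct the extremal function below an obstacle. Its regularity comes from translation invariance, in the manner of \cite{BT76}.

\subsection{The envelope}

\begin{lemma}[Envelope]\label{lem:envelope}
Let $\phi=\min_j\phi_j$, where the finitely many $\phi_j$ are smooth with bounded first and second derivatives. Assume that $\phi\not\equiv0$ and that $\max\{-1,C_0\kappa\}\le\phi\le0$ for some $C_0>0$. Let $u$ be the supremum of all psh functions $v\le\phi$.
\begin{enumerate}
\item[(a)] The function $u$ is psh, Lipschitz, and of class $C^{1,1}$, and $\max\{-1,C_0\kappa\}\le u<0$.
\item[(b)] At almost every $q$, either $\det\Hs u(q)=0$, or there is a $j$ with $u(q)=\phi_j(q)$ and $0\le\Hs u(q)\le\Hs\phi_j(q)$.
\item[(c)] For every $t>0$, one has $\Cp_V\{u<-t\}\lesssim t^{-n}\int\det\Hs u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\max\{-1,C_0\kappa\}$ is a competitor. Let $M$ bound the first and second derivatives of the $\phi_j$. If $v$ is a competitor, so is $v(\cdot+h)-M|h|$. Thus $u$ is Lipschitz, and therefore psh. Since $\phi-M|q|^2/2$ is concave,
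\[
 \tfrac12\bigl(u(\cdot+h)+u(\cdot-h)-M|h|^2\bigr)
\]
is also a competitor. Hence $D^2u\le M$ in the sense of distributions. The Laplacian of $u$ is the trace of $\Hs u$ and is nonnegative, so also $D^2u\ge-3nM$. This gives $u\in C^{1,1}$. If $u(q)=0$, the maximum principle for $s\mapsto u(q+\im((q'-q)s))$ gives $u(q')=0$ for every $q'$, contradicting $\phi\not\equiv0$.

(b) At almost every $q$, the function $u$ has a second order Taylor polynomial $Q$, and $\Hs Q\ge0$. If $u(q)=\phi_j(q)$, then $D^2u(q)\le D^2\phi_j(q)$, and \eqref{eq:line} applies. Suppose that $u(q)<\phi(q)$ and $\Hs Q>0$. For small $\eta>0$, the function
\[
 v(q')=Q(q')-\eta|q'-q|^2+\eta\rho^2/2
\]
is psh. For small $\rho$, it is less than $\phi$ on $|q'-q|\le\rho$ and less than $u$ on $|q'-q|=\rho$. Replacing $u$ by $\max\{u,v\}$ in this ball gives a competitor that exceeds $u$ at $q$, which is impossible.

(c) The mollifications $u_\rho$ are psh and converge uniformly to $u$. Their second derivatives converge boundedly almost everywhere. For small $\rho$,
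\[
 \{u<-t\}\subset\{u_\rho<-t/2\}\subset\{u_\rho<-t/4\}\subset\{u<-t/8\},
\]
and the last set is bounded. Apply Lemma~\ref{lem:sublevel}(a) to $u_\rho$ and let $\rho\to0$.
\end{proof}

\subsection{The reciprocal of the envelope}

Let $E$ be as in Theorem~\ref{thm:center}, and take the obstacle
\[
 \phi(q)=\min_{x\in E}\kappa(q-x)\ge2R\,\kappa(q).
\]
Let $u$ be its envelope, and put $b=-1/u$. Lemma~\ref{lem:envelope} gives
\begin{equation}\label{eq:mass}
 \int\det\Hs u\le\#E\int\det\Hs\kappa\lesssim\#E,\qquad
 b(q)\ge\max\Bigl\{1,\frac{|q|}{2R}\Bigr\}.
\end{equation}
When $n=1$, the next result is a form of the familiar gradient bound for the reciprocal of a Newtonian potential in $\R^3$; compare \cite{Col}.

\begin{proposition}[Lipschitz estimate]\label{prop:lip}
One has $|b(q)-b(q')|\le2|q-q'|$ for all $q,q'\in\wt V$.
\end{proposition}

\begin{proof}
The function $-1/\phi$ is $1$-Lipschitz, and $b\le-1/\phi$. Hence the maximum
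\[
 b^\sharp(q)=\max_{h\in\wt V}\bigl(b(q+h)-2|h|\bigr)
\]
is attained, $b^\sharp$ is $2$-Lipschitz, and $b\le b^\sharp\le-1/\phi$. We claim that $u^\sharp=-1/b^\sharp$ is psh. Since $u\le u^\sharp\le\phi$, this gives $u^\sharp=u$ and proves the proposition.

We use the Blaschke--Privalov criterion \cite[\S3.2]{AG}: a continuous function is subharmonic if, at each point, its mean over the sphere of radius $\rho$ is at least its value at the center minus $o(\rho^2)$. It suffices to check this at $s=0$ for $s\mapsto u^\sharp(q+\im(ws))$, with $q$ and $w$ arbitrary. Let $h$ attain the maximum at $q$. If $h=0$, then $u^\sharp\ge u$ with equality at $q$, and the criterion holds.

Suppose that $h\ne0$. Then $\nabla b(q+h)=2h/|h|$. We let $h$ move with $s$. Put
\[
 a=\frac{2h^*w}{|h|\,b^\sharp(q)}\in\HH
\]
and
\[
 b_1(s)=b\bigl(q+h+\im((w+ha)s)\bigr),\qquad b_2(s)=2|h+\im(has)| .
\]
By the definition of $b^\sharp$,
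\begin{equation}\label{eq:touch}
 b^\sharp(q+\im(ws))\ge b_1(s)-b_2(s),
\end{equation}
with equality at $s=0$. The differentials at $0$ are
\[
 \mathrm db_2(s)=b_2(0)\re(as),\qquad
 \mathrm db_1(s)=\frac{2\re(h^*ws)}{|h|}+b_2(0)\re(as)=b_1(0)\re(as).
\]
Put $x_j(s)=-1/b_j(s)$ and $x=(x_1,x_2)$. Since $u\in C^{1,1}$, we obtain
\[
 x(s)=(1-\re(as))\,x(0)+O(|s|^2).
\]
The function $\gamma(x)=(1/x_1-1/x_2)^{-1}$ is smooth near $x(0)$ and homogeneous of degree one. Expanding it about the point $(1-\re(as))x(0)$ and using Euler's identity gives
\[
 \gamma(x(s))=c_1x_1(s)+c_2x_2(s)+O(|s|^4),\qquad (c_1,c_2)=\nabla\gamma(x(0)).
\]
Here $c_1>0$, and $x_1$ is subharmonic because $u$ is psh. The function $x_2$ is smooth near $0$. Its Laplacian vanishes at $0$ by \eqref{eq:line}, because
\[
 \Hs(-1/|\cdot|)(h)=3|h|^{-3}\bigl(I-hh^*/|h|^2\bigr)
\]
annihilates $ha$. Thus $\gamma(x(s))$ satisfies the criterion at $0$. By \eqref{eq:touch}, $u^\sharp(q+\im(ws))\ge\gamma(x(s))$ for small $s$, with equality at $0$. The claim follows.
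\end{proof}

\subsection{Proof of the centering theorem}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
Define
\[
 E^\star=\{q\in\wt V:b(Rq)<8R\}.
\]
By \eqref{eq:mass}, $E^\star\subset B_{16R}$. Proposition~\ref{prop:lip} gives
\[
 R(E^\star+B_1)\subset\{b<10R\}=\{u<-1/(10R)\}.
\]
Lemma~\ref{lem:envelope}(c), \eqref{eq:mass}, and \eqref{eq:scaling} now yield $\Cp_V(E^\star+B_1)\lesssim\#E$.

For the second assertion, we may assume that $c\perp F$ and that
\[
 S=\{x\in F:c+x\in E+B_1\}
\]
is nonempty. Then $|c|\le2R$ and $S\subset B_{2R}$. On $c+S+B_1^F$ we have $u\le\phi\le-1/\sqrt5$. Let $v(q)=u_\rho(c+q)$ for $q\in\wt F$, where $u_\rho$ is a mollification. For small $\rho$, Proposition~\ref{prop:lip} gives
\begin{gather*}
 S+B_1^F\subset\{v<-1/3\},\\
 \{v<-1/(3R)\}\subset\{q\in\wt F:b(c+q)<4R\}\subset RE^\star\cap\wt F .
\end{gather*}
Apply both parts of Lemma~\ref{lem:sublevel} in $\wt F$, with $s=-1/3$ and $t=-1/(3R)$. Since $t-s\ge1/6$,
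\[
 \Cp_F(S+B_1^F)\lesssim\int_{\{v<t\}}\det\Hs v
 \le R^{-d}\Cp_F(RE^\star\cap\wt F)=\Cp_F(E^\star\cap\wt F).
\]
Lemma~\ref{lem:lower}(a) completes the proof.
\end{proof}

\begin{remark}[Capacity cannot be replaced by volume]\label{rem:lebesgue}
In $V=\im\HH\times\HH\cong\R^7$, consider the subspaces $F_v=\{(t,vt):t\in\im\HH\}$ with $|v|\le1$. The map $(t,v)\mapsto(t,vt)$ has Jacobian $|t|^4$, so every Borel set $A\subset V$ satisfies $|A|_7\gtrsim\int|A\cap F_v|_3^{7/3}\dd v$. On the other hand, $v\mapsto vt-\mathbf iv$ has rank two when $|t|=1$. The set $\{(t,vt-\mathbf iv):|t|=1,\ |v|\le1\}$ therefore has dimension four. Its $\delta$-neighborhood has volume $O(\delta^3)$, which is much less than $\delta^{7/3}$, yet it meets each translate $(0,-\mathbf iv)+F_v$ in measure $\gtrsim\delta$. For this family, translation does produce a power gain.
\end{remark}

\section{A local slicing inequality}\label{sec:slice}

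We next compare the capacity of a set with the capacities of its sections by a rotating subspace. Let $L\subset V$ be a nonzero subspace, and let $e_1,\dots,e_\nu$ be an orthonormal basis of $L^\perp$, where $\nu\ge1$. Suppose that $Y_1,\dots,Y_\nu\in\mathfrak{so}(V)$ and $q_0\in\wt L$ satisfy
\begin{equation}\label{eq:diagonal}
 Y_jq_0=e_j\otimes a_j,\qquad a_j\in\im\HH\setminus\{0\}.
\end{equation}
This diagonal form will come from the root space decomposition. Put $g(y)=\exp(\sum_jy_jY_j)$ for $y\in\R^\nu$. Let $Z$ be another Euclidean space, possibly zero, on which $g(y)$ acts trivially. Constants in this section may depend on all these data.

\begin{proposition}[Slicing]\label{prop:slice}
For every $\eps>0$ there is an $\eta>0$ such that, for all $0<\delta\le\eta$ and all open $A\subset\wt V\times\wt Z$,
\[
 \int_{|y|<\eta}\Cp_{L\oplus Z}\Bigl(g(y)^{-1}A\cap\bigl(B^L(q_0,\eta)\times\wt Z\bigr)\Bigr)\dd y
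 \lesssim\delta^{-\eps}\Cp_{V\oplus Z}(A+B_\delta^V).
\]
\end{proposition}

The proof uses a bounded psh function whose Hessian is large in the directions normal to the slices. Let $\mathcal N=\bigoplus_je_j\otimes a_j^\perp$, where $a_j^\perp$ is the plane orthogonal to $a_j$ in $\im\HH$. Thus $\dim\mathcal N=2\nu$. Define
\[
 \Gamma(y,p,P)=g(y)(p+P),\qquad (y,p,P)\in\R^\nu\times\wt L\times\mathcal N .
\]
By \eqref{eq:diagonal}, the differential of $\Gamma$ at $(0,q_0,0)$ is an isomorphism onto $\wt V$. Hence $(y,p,P)$ are coordinates on
\[
 U_\rho=\Gamma\{|y|<\rho,\ |p-q_0|<\rho,\ |P|<\rho\}
\]
for small $\rho$. The differential of the coordinate $P$ at $q_0$ is the orthogonal projection $\pi$ onto $\mathcal N$. Write $\Pi_y$ for the orthogonal projection of $V$ onto $g(y)L^\perp$.

\begin{lemma}[Barrier]\label{lem:barrier}
For $0<\eps<1$ there are $\eta,c>0$ with the following property. For each $0<\delta\le\eta$ there is a smooth psh function $\Psi$ on $\wt V$ such that $|\Psi|\lesssim1$ and
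\[
 \Hs\Psi\ge I+c\,\delta^{\eps-2}\Pi_y
\]
at every point $\Gamma(y,p,P)\in U_{2\eta}$ with $|P|<\delta$.
\end{lemma}

\begin{proof}
On $\mathcal N$, put $\varrho=(|P|^2+\delta^2)^{1/2}$ and $f=\varrho^\eps$. Then $|Df|\le\varrho^{\eps-1}$ and $|D^2f|\le3\varrho^{\eps-2}$. Each $a_j^\perp$ has dimension two, so $\Hs(|\pi q|^2)=4\Pi_0$. Since $PP^*\le|P|^2\Pi_0$, the chain rule gives
\begin{equation}\label{eq:model}
 \Hs(f\circ\pi)=2\eps\varrho^{\eps-2}\Pi_0-\eps(2-\eps)\varrho^{\eps-4}PP^*\ge\eps^2\varrho^{\eps-2}\Pi_0 .
\end{equation}

Now let $\psi(q)=f(P(q))$ on $U_{3\eta}$. At $q=\Gamma(y,p,P)$ we have
\[
 D^2\psi[\zeta,\zeta]=D^2f[DP\,\zeta,DP\,\zeta]+Df\bigl(D^2P[\zeta,\zeta]\bigr).
\]
The coordinate $P$ is constant on $q+g(y)\wt L$ near $q$. Therefore $DP$ vanishes on $g(y)\wt L$, and $D^2P$ vanishes on $g(y)\wt L\times g(y)\wt L$. Moreover, $\|DP\circ g(y)-\pi\|\le C\eta$, with $C$ independent of $\eta$ and $\eps$. By \eqref{eq:line} and \eqref{eq:model},
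\[
 w^*(\Hs\psi)w\ge(\eps^2-C\eta)\varrho^{\eps-2}|\Pi_yw|^2-C\varrho^{\eps-1}|\Pi_yw||w| .
\]
Similarly, $|D\psi[\im(we)]|\le C\varrho^{\eps-1}|\Pi_yw|$ for each unit quaternion $e$.

Fix $\eta$ with $C\eta\le\eps^2/2$. Choose $\chi\in C_c^\infty(U_{3\eta})$ with $0\le\chi\le1$ and $\chi=1$ on $U_{2\eta}$. Leibniz's rule and $\varrho\lesssim1$ give
\begin{align*}
 w^*\Hs(\chi^2\psi)w
 &\ge\tfrac12\eps^2\chi^2\varrho^{\eps-2}|\Pi_yw|^2-C'\chi\varrho^{\eps-1}|\Pi_yw||w|-C'|w|^2\\
 &\ge\tfrac14\eps^2\chi^2\varrho^{\eps-2}|\Pi_yw|^2-C''|w|^2,
\end{align*}
where $C'$ and $C''$ are independent of $\delta$. By \eqref{eq:kappa}, we may take $\Psi=\chi^2\psi+C_1\kappa$ with $C_1$ large and independent of $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slice}]
Take $\eta$ and $\Psi$ from Lemma~\ref{lem:barrier}, and regard $\Psi$ as a function on $\wt V\times\wt Z$. We prove the estimate with $\delta^{-\nu\eps}$, which suffices. By monotone convergence, we may replace $A$ on the left by an open set $A'$ with compact closure in $A$. Let $A'_y$ be the corresponding section.

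Choose $\chi\in C_c^\infty(A+B^V_\delta)$ with $0\le\chi\le1$ and $\chi=1$ near the closure of $A'+B^V_{\delta/2}$. Let $u$ be the envelope of $-\chi$. By Lemma~\ref{lem:envelope}, $-1\le u<0$, and $\det\Hs u=0$ almost everywhere outside $\supp\chi$. Testing the capacity with mollifications of $u+1$ gives
\[
 \int\det\Hs u\le\Cp_{V\oplus Z}(A+B^V_\delta).
\]
By Lemma~\ref{lem:envelope}(c), a sufficiently fine mollification $v$ of $u$ has the following properties. It is smooth and psh, $-1\le v\le0$, and $v=-1$ on $A'+B^V_{\delta/2}$. The set $O=\{v<-1/2\}$ is bounded, and
\begin{equation}\label{eq:O}
 \Cp_{V\oplus Z}(O)\lesssim\Cp_{V\oplus Z}(A+B_\delta^V).
\end{equation}

For $|y|<\eta$ and $P\in\mathcal N$ with $|P|<\delta/2$, define a psh function on $\wt L\times\wt Z$ by
\[
 v_{y,P}(p,z)=v(\Gamma(y,p,P),z)+\frac{|p-q_0|^2}{8\eta^2}.
\]
It is less than $-7/8$ on $A'_y$. On the set $O_{y,P}=\{v_{y,P}<-1/2\}$ we have $|p-q_0|<2\eta$ and $(\Gamma(y,p,P),z)\in O$. In particular, $O_{y,P}$ is bounded. On this set, Lemma~\ref{lem:barrier} and \eqref{eq:block} give
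\[
 \det\Hs(v+\Psi)\ge(c\,\delta^{\eps-2})^\nu\det(\Hs v+I_V)_{g(y)L\oplus Z}
 \gtrsim\delta^{(\eps-2)\nu}\det\Hs v_{y,P},
\]
where $I_V$ is the projection onto $V$. Lemma~\ref{lem:sublevel}(a) therefore yields
\[
 \Cp_{L\oplus Z}(A'_y)\lesssim\delta^{(2-\eps)\nu}\int_{O_{y,P}}\det\Hs(v+\Psi)\bigl(\Gamma(y,p,P),z\bigr)\dd p\dd z .
\]
Integrate in $y$ and $P$. The variable $P$ ranges over a set of volume $\asymp\delta^{2\nu}$, and $\Gamma$ is injective with Jacobian $\asymp1$ on the region in question. Hence
\[
 \int_{|y|<\eta}\Cp_{L\oplus Z}(A'_y)\dd y\lesssim\delta^{-\nu\eps}\int_O\det\Hs(v+\Psi)\lesssim\delta^{-\nu\eps}\Cp_{V\oplus Z}(O),
\]
because $v+\Psi$ is psh and bounded uniformly in $\delta$. Now use \eqref{eq:O}.
\end{proof}

\section{The rootwise integration inequality}\label{sec:induction}

\subsection{Levi subsystems}

We recall the restricted root decomposition \cite[Chapter~VI, \S4]{Kna}. One has an orthogonal sum $\fp=\fa\oplus\bigoplus_{\alpha\in\Phi^+}\fp_\alpha$. Each $\fp_\alpha$ has an orthonormal basis $e_{\alpha,j}$, $1\le j\le m_\alpha$, and there are $Y_{\alpha,j}\in\mathfrak k$ with
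\begin{equation}\label{eq:roots}
 [Y_{\alpha,j},X]=\alpha(X)e_{\alpha,j},\qquad X\in\fa .
\end{equation}
Indeed, write $e_{\alpha,j}=\xi-\vartheta\xi$, where $\xi\in\mathfrak g_\alpha$ and $\vartheta$ is the Cartan involution, and take $Y_{\alpha,j}=-\xi-\vartheta\xi$.

Identify $\fa$ with its dual. A \emph{Levi subsystem} is a set $\Theta\subset\Phi$ such that $\Theta=\Phi\cap\fa_\Theta$, where $\fa_\Theta=\operatorname{span}\Theta$. Let $Z_\Theta$ be the orthogonal complement of $\fa_\Theta$ in $\fa$, and put $\Theta^+=\Theta\cap\Phi^+$. The centralizer of $Z_\Theta$ in $\fp$ is
\[
 \fl_\Theta=\fa\oplus\bigoplus_{\alpha\in\Theta^+}\fp_\alpha .
\]
It is preserved by the centralizer $K_\Theta$ of $Z_\Theta$ in $K$. This is a compact group whose Lie algebra contains $Y_{\alpha,j}$ for $\alpha\in\Theta^+$. Put
\[
 \Omega_\Theta(q)=\prod_{\alpha\in\Theta^+}(1+|\alpha(q)|)^{m_\alpha},\qquad q\in\wt\fa .
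\]

\subsection{Induction on the rank}

Theorem~\ref{thm:weyl} is the case $\Theta=\Phi$, $\tau=1$ of the following statement.

\begin{proposition}\label{prop:levi}
Let $\Theta$ be a Levi subsystem, and let $\eps,\tau>0$. For all $R\ge2$, $J>0$, and open $A\subset B_R\subset\wt\fl_\Theta$,
\begin{equation}\label{eq:levi}
 J\int_{K_\Theta}\Cp_\fa\bigl(k^{-1}A\cap\{\Omega_\Theta>J\}\bigr)\dd k\lesssim_\tau R^\eps\Cp_{\fl_\Theta}(A+B_\tau).
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $\dim\fa_\Theta$. If $\Theta=\varnothing$, then $\Omega_\Theta=1$ and $K_\Theta$ acts trivially on $\fl_\Theta=\fa$, so the assertion is clear. Let $\Theta\ne\varnothing$, and write $q'$ for the component of $q\in\wt\fa$ in $\wt\fa_\Theta$. By subadditivity, we may cover $\wt\fa\cap B_R$ by $O(\log R)$ open sets and treat each separately.

\emph{The bounded region.} On $\{|q'|<2\}$ the function $\Omega_\Theta$ is bounded, so this region contributes only if $J\lesssim1$. In that case Lemma~\ref{lem:lower}(b), applied to $k^{-1}A$, gives the required bound.

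\emph{The local data.} Let $q_0\in\wt\fa_\Theta$ with $1\le|q_0|\le2$. Then
\[
 \Xi=\{\alpha\in\Theta:\alpha(q_0)=0\}
\]
is a Levi subsystem of smaller rank. Put $Z=Z_\Theta$, and define $V$ and $L$ by the orthogonal decompositions
\[
 \fl_\Theta=V\oplus Z,\qquad \fl_\Xi=L\oplus Z .
\]
The vectors $e_{\alpha,j}$ with $\alpha\in\Theta^+\setminus\Xi$ form an orthonormal basis of the complement of $L$ in $V$. Let $\nu$ be their number. By \eqref{eq:roots},
\[
 (\operatorname{ad}Y_{\alpha,j})\,q_0=e_{\alpha,j}\otimes\alpha(q_0),
\]
so \eqref{eq:diagonal} holds, and each $g(y)$ is the action of an element of $K_\Theta$. Let $\eta=\eta(q_0)$ be given by Proposition~\ref{prop:slice}.

Finitely many balls with centers $q_0$ and radii $\eta(q_0)/2$ cover the shell $1\le|q'|\le2$. We may assume that $\tau$ is less than each of these numbers $\eta(q_0)$. Fix one center and a dyadic number $1\le\lambda\le R$, and put
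\[
 D=B^L(\lambda q_0,\lambda\eta/2)\times\wt Z,\qquad D'=B^L(\lambda q_0,\lambda\eta)\times\wt Z .
\]
It remains to estimate the contribution of $D\cap\wt\fa$ to \eqref{eq:levi}.

\emph{The roots in $\Xi$.} The subgroup $K_\Xi\subset K_\Theta$ fixes $q_0$ and every point of $Z$, so it preserves $D$. On $D\cap\wt\fa$ we have $\Omega_\Theta\le C\lambda^\nu\Omega_\Xi$. For each $k\in K_\Theta$, apply the induction hypothesis to the open set $k^{-1}A\cap D\subset\wt\fl_\Xi$, with $J/(C\lambda^\nu)$ and $\tau/2$ in place of $J$ and $\tau$. Then integrate in $k$. Writing $A_1=A+B_{\tau/2}$, we obtain
\begin{equation}\label{eq:inner}
\begin{aligned}
 &J\int_{K_\Theta}\Cp_\fa\bigl(k^{-1}A\cap D\cap\{\Omega_\Theta>J\}\bigr)\dd k\\
 &\qquad\lesssim_\tau R^\eps\lambda^\nu\int_{K_\Theta}\Cp_{\fl_\Xi}(k^{-1}A_1\cap D')\dd k .
\end{aligned}
\end{equation}

\emph{The roots outside $\Xi$.} In the last integral, replace $k$ by $kg(y)$ and average over $|y|<\eta$. For fixed $k$, apply Proposition~\ref{prop:slice} to $\lambda^{-1}k^{-1}A_1$, with $\delta=\tau/(2\lambda)$. Since $\dim\fl_\Theta-\dim\fl_\Xi=\nu$, the scaling law \eqref{eq:scaling} gives
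\begin{equation}\label{eq:outer}
 \lambda^\nu\int_{K_\Theta}\Cp_{\fl_\Xi}(k^{-1}A_1\cap D')\dd k\lesssim_\tau\lambda^\eps\Cp_{\fl_\Theta}(A+B_\tau).
\end{equation}

Combining \eqref{eq:inner} and \eqref{eq:outer} and summing over $q_0$ and $\lambda$ proves \eqref{eq:levi} with $R^{2\eps}\log R$ in place of $R^\eps$. As $\eps$ is arbitrary, the induction is complete.
\end{proof}

\section{Estimates for the maximal function and for orbital integrals}\label{sec:final}

\subsection{Sublevel sets of the root product}

The exponent $n/r$ comes from the next lemma, which is the only place where $G$ must be simple. It is a capacity version of a volume estimate of Clerc \cite[\S6]{Cle}. The use of the Cauchy--Binet formula is borrowed from Ball's proof of the geometric Brascamp--Lieb inequality \cite{Bal}.

\begin{lemma}\label{lem:small}
For $R\ge2$ and $J>0$,
\[
 \Cp_\fa\{q\in\wt\fa\cap B_R:\Omega(q)<J\}\lesssim(\log R)^rJ^{r/N}.
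\]
\end{lemma}

\begin{proof}
Put $\hat\alpha=\alpha/|\alpha|$ and $c_\alpha=rm_\alpha/N$. The symmetric operator $\sum_{\alpha\in\Phi^+}c_\alpha\hat\alpha\otimes\hat\alpha$ has trace $r$ and commutes with the Weyl group, which acts irreducibly on $\fa$. It is therefore the identity. By the Cauchy--Binet formula,
\[
 \det\Bigl(\sum_{\alpha\in\Phi^+}t_\alpha c_\alpha\,\hat\alpha\otimes\hat\alpha\Bigr)=\sum_{\mathcal B}c_{\mathcal B}\prod_{\beta\in\mathcal B}t_\beta,\qquad c_{\mathcal B}\ge0,
\]
where $\mathcal B$ runs over the bases of $\fa$ contained in $\Phi^+$. Evaluating and differentiating at $t=(1,\dots,1)$ gives $\sum_{\mathcal B}c_{\mathcal B}=1$ and $\sum_{\mathcal B\ni\alpha}c_{\mathcal B}=c_\alpha$. Hence
\[
 \min_{\mathcal B}\prod_{\beta\in\mathcal B}(1+|\beta(q)|)\le\prod_{\mathcal B}\prod_{\beta\in\mathcal B}(1+|\beta(q)|)^{c_{\mathcal B}}=\Omega(q)^{r/N}.
\]
The set in question is thus covered by $O((\log R)^r)$ boxes
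\[
 \{q:|\beta(q)|<2^{j_\beta}\text{ for all }\beta\in\mathcal B\},\qquad\prod_{\beta\in\mathcal B}2^{j_\beta}\le2^rJ^{r/N}.
\]
By \eqref{eq:scaling}, each box has capacity $\lesssim J^{r/N}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:square}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $p=n/r$ and $R=1/\delta$. The arbitrarily small number $\eps$ may change from line to line. For a finite set $E\subset\fp\cap B_{CR}$, define
\[
 M_E(k)=\sup_{c\in\fp}\bigl|(E+B_1)\cap(c+k\fa)\bigr|_r .
\]
We first show that
\begin{equation}\label{eq:discrete}
 \int_KM_E(k)^p\dd k\lesssim R^\eps\,\#E .
\end{equation}
Assume $E\ne\varnothing$, take $E^\star$ from Theorem~\ref{thm:center}, and put $m(k)=\Cp_\fa(k^{-1}E^\star\cap\wt\fa)$. Then $M_E\lesssim(\log R)^rm$. Given $t>0$, let $J=c\,(t/(\log R)^r)^{N/r}$ with $c$ small. By Lemma~\ref{lem:small}, the set $k^{-1}E^\star\cap\{\Omega<2J\}$ has capacity at most $t/2$. Thus $m(k)>t$ implies
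\[
 \Cp_\fa\bigl(k^{-1}E^\star\cap\{\Omega>J\}\bigr)>t/2 .
\]
Theorems~\ref{thm:weyl} and~\ref{thm:center} give
\[
 Jt\,|\{k:m(k)>t\}|\lesssim R^\eps\Cp_\fp(E^\star+B_1)\lesssim R^\eps\,\#E .
\]
Since $1+N/r=p$, it follows that $t^p|\{M_E>t\}|\lesssim R^\eps\#E$ for all $t>0$. As $M_E\lesssim R^r$, summing over dyadic $1\le t\lesssim R^r$ proves \eqref{eq:discrete}.

A plate meets boundedly many cubes of the unit grid. Hence $(\cK_\delta f)^p\lesssim\sum_j(\cK_\delta f_j)^p$, where the $f_j$ are the restrictions of $f$ to these cubes. By translation invariance, we may therefore assume that $f$ is supported in a unit cube containing the origin.

Put $g(x)=|f(x/R)|$, so that $\|g\|_p=R^r\|f\|_p$. Partition $\fp$ into cubes $Q$ of diameter $1/2$, and put $a_Q=\int_Qg$. Then $\|a\|_{\ell^p}\lesssim\|g\|_p$. For $t>0$, let $E_t$ be the set of centers of the cubes with $a_Q>t$. Those of these cubes that meet a plate $x+RT_k^\delta$ lie in $(E_t+B_1)\cap(x+k\fa+B_2)$. By Fubini's theorem, their number is $\lesssim M_{E_t}(k)$. Consequently,
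\[
 \cK_\delta f(k)\lesssim R^{-r}\int_0^\infty M_{E_t}(k)\dd t .
\]
We have $\#E_t\le\min\{CR^n,t^{-p}\|a\|_{\ell^p}^p\}$, and $E_t$ is empty for $t>\|a\|_{\ell^p}$. Minkowski's inequality and \eqref{eq:discrete} now give
\[
 \|\cK_\delta f\|_p\lesssim R^{\eps-r}\int_0^\infty(\#E_t)^{1/p}\dd t
 \lesssim R^{\eps-r}(\log R)\|a\|_{\ell^p}\lesssim R^{2\eps}\|f\|_p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
The exponent dual to $p_c/2$ is $n/r$. It therefore suffices to show that
\[
 \sum_\theta\int_{B_R}|\cE(f1_\theta)|^2g\lesssim R^\eps\|f\|_{p_c}^2\|g\|_{n/r}
\]
for all $g\ge0$. Put $\delta=R^{-1/2}$ and $g_R=g(R\,\cdot)$. Fix a Schwartz function $\varphi$ with $|\varphi|\ge1$ on $B_1$ and compactly supported Fourier transform, and let $F_\theta=\varphi(\cdot/R)\,\cE(f1_\theta)$. A ball of radius $C/R$ has $\sigma$-measure $O(R^{-N})$. Plancherel's theorem and the Cauchy--Schwarz inequality therefore give
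\[
 \|F_\theta\|_2^2\lesssim R^r\int_\theta|f|^2\dd\sigma .
\]

Let $k\Lambda$ be any point of $\theta$. By \eqref{eq:roots} and the regularity of $\Lambda$, the normal space of the orbit at $k\Lambda$ is $k\fa$. Hence the Fourier transform of $F_\theta$ is supported in
\[
 k\Lambda+\{k(X+Y):X\in\fa,\ Y\in\fa^\perp,\ |X|\le CR^{-1},\ |Y|\le CR^{-1/2}\}.
\]
Thus $F_\theta=F_\theta*\omega$, where $|\omega|$ is bounded by an even, rapidly decreasing bump function of integral $O(1)$ adapted to the dual plate $RT_k^\delta$. It follows that $|F_\theta|^2\lesssim|F_\theta|^2*|\omega|$, and so
\[
 \int|F_\theta|^2g\lesssim\|F_\theta\|_2^2\,\cK_\delta g_R(k).
\]
This holds for every $k$ with $k\Lambda\in\theta$. Summing over $\theta$ and applying H\"older's inequality and Theorem~\ref{thm:main}, we obtain
\[
 \sum_\theta\int|F_\theta|^2g\lesssim R^r\int_K|f(k\Lambda)|^2\,\cK_\delta g_R(k)\dd k
 \lesssim R^{r+\eps}\|f\|_{p_c}^2\|g_R\|_{n/r}.
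\]
Since $\|g_R\|_{n/r}=R^{-r}\|g\|_{n/r}$, the proof is complete.
\end{proof}

\begin{remark}[Sharpness of the exponent]
Take $f=1$ and a partition with $\sigma(\theta)\asymp R^{-N/2}$. If $k\Lambda\in\theta$, then $|\cE1_\theta|\gtrsim R^{-N/2}$ on $k\fa\cap B_{cR}$. The Cartan subspaces cover $\fp$, so the square function has $L^p(B_R)$ norm $\gtrsim R^{n/p-N/2}$. Hence Theorem~\ref{thm:square} fails for every exponent $p<p_c$.
\end{remark}

\end{document}
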